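\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Uniform estimates in the full Banach range]{Uniform estimates for multilinear singular multipliers in the full Banach range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $n$-linear forms with symbols singular along a line obey $L^p$ estimates, uniformly in the line, for all $n\ge3$ and $1<p_j<\infty$. This removes the restriction $p_j>2$ from a theorem of Muscalu, Tao and Thiele, and the new range is optimal. The proof also gives a Carleson--Hunt theorem for multipliers singular along subspaces.
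\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to find all the Banach exponents for which multilinear operators with modulation symmetry stay bounded as their singular set degenerates.

Let $n\ge3$ and $\HH:=\{\xi\in\R^n:\xi_1+\dots+\xi_n=0\}$. For a bounded function $\mu$ on $\HH$ and Schwartz functions $f_j$ on $\R$, put
\[
\Lambda_\mu(f_1,\dots,f_n):=\int_{\HH}\mu(\xi)\widehat{f_1}(\xi_1)\cdots\widehat{f_n}(\xi_n)\,d\xi_1\cdots d\xi_{n-1}.
\]
Let $v\in\HH$ have nonzero coordinates, and write $D_v:=\diag(v)$ and $\one:=(1,\dots,1)$. We call $\mu$ \emph{adapted to $v$} if, on the hyperplane $D_v^{-1}\HH$,
\[
|\nabla^a(\mu\circ D_v)(\eta)|\le\dist(\eta,\R\one)^{-a}
\]
for sufficiently many $a\ge0$. Such a symbol is singular along $\R v$. For $n=3$, the symbol equal to $\pm1$ on the two sides of this line gives the bilinear Hilbert transform. For fixed $v$ these forms were estimated in \cite{LT1,LT2,MTT}, with constants that blow up as a coordinate of $v/|v|$ tends to zero. The \emph{uniform problem} asks for which exponents with $\sum_j1/p_j=1$ one has
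\begin{equation}\label{unif}
|\Lambda_\mu(f_1,\dots,f_n)|\le C\prod_{j=1}^n\|f_j\|_{p_j}
\end{equation}
with $C$ independent of $v$ and of the adapted symbol $\mu$. The following result is due to Muscalu, Tao and Thiele \cite{MTTu}.

\begin{theorem}\label{mtt}
The uniform estimate \eqref{unif} holds if $2<p_j<\infty$ for all $j$.
\end{theorem}

For the bilinear Hilbert transform the question goes back to Calder\'on. There, uniform bounds were obtained by Thiele \cite{Th}, by Grafakos and Li \cite{GL} in the local $L^2$ range, by Li \cite{Li} beyond it, and by Uraltsev and Warchalski \cite{UW} in the full range. A Walsh model is treated in \cite{OT}. For $n\ge4$ we know of no uniform estimate outside the range of Theorem \ref{mtt}. See \cite{CHL} for singular curves that avoid the degenerate directions, and \cite{Va} for recent work on degenerate singular sets. Our main theorem is the following.

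\begin{theorem}\label{main}
Let $n\ge3$, $1\le p_j\le\infty$ and $\sum_j1/p_j=1$. The uniform estimate \eqref{unif} holds if and only if $1<p_j<\infty$ for all $j$.
\end{theorem}

The proof comes from a different subject. For $n\ge1$ and $m\in L^\infty(\R^n)$ define
\begin{gather*}
T_m(f_1,\dots,f_n)(x):=\int_{\R^n}m(\xi)\prod_{j=1}^n\widehat{f_j}(\xi_j)e^{2\pi ix\xi_j}\,d\xi,\\
C_m(f_1,\dots,f_n):=\sup_{N\in\R^n}|T_{m(\cdot-N)}(f_1,\dots,f_n)|.
\end{gather*}
Li and Muscalu \cite{LM} extended the Carleson--Hunt theorem \cite{Ca,Hu} as follows.

\begin{theorem}\label{lm}
If $m$ is a Mikhlin symbol, singular only at the origin, then $C_m$ maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$ whenever $1<p_j\le\infty$ and $0<1/p=\sum_j1/p_j$.
\end{theorem}

Now let $\Gamma\subset\R^n$ be a subspace of dimension $r\ge0$ which is a graph over every set of $r$ coordinates. Fix $\kappa\ge1$ such that
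\begin{equation}\label{nondeg}
|\gamma|\le\kappa\max_{j\in J}|\gamma_j|\qquad(\gamma\in\Gamma,\ J\subset\{1,\dots,n\},\ |J|=r).
\end{equation}
Suppose that, for sufficiently many multi-indices $\alpha$,
\begin{equation}\label{mikh}
|\partial^\alpha m(\eta)|\lesssim\dist(\eta,\Gamma)^{-|\alpha|}.
\end{equation}
For an invertible diagonal matrix $D$ put $m_D:=m\circ D^{-1}$.

\begin{theorem}\label{op}
Let $1<p_j<\infty$ and $1/p=\sum_j1/p_j$, and assume
\begin{equation}\label{range}
\sum_{j=1}^n\min\Big(\frac12,\frac1{p_j'}\Big)>r.
\end{equation}
The following operators map $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$, with bounds independent of $D$:
\begin{itemize}
\item[(a)] $T_{m_D}$, if $r=1$;
\item[(b)] $C_{m_D}$, if $m(\cdot+\gamma)=m$ for all $\gamma\in\Gamma$.
\end{itemize}
\end{theorem}

Part (a) implies the estimates of Theorem \ref{main}. Part (b) contains the finite exponent case of Theorem \ref{lm}, and applies whenever $r<n/2$ and $2\le p_j<\infty$. For $r\ge1$ it appears to be new even for $D=\mathrm{Id}$. For example, it bounds
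\[
\sup_{N\in\R^2}\Big|\,\mathrm{p.v.}\!\int_{\R^2}f_1(x-\beta_1y_1)f_2(x-\beta_2y_2)f_3(x+\beta_3(y_1+y_2))K(y)e^{2\pi iN\cdot y}\,dy\Big|
\]
uniformly in $\beta_j\neq0$, for a smooth homogeneous Calder\'on--Zygmund kernel $K$. Section \ref{sharp} shows that \eqref{range} is sharp in (a) up to the case of equality, and that the invariance in (b) cannot be dropped. The bilinear Hilbert transform case of Theorem \ref{main} is not new, and we do not recover the estimates of \cite{Li,UW} outside the Banach range.

The idea we take from \cite{LM} is to give each function its own frequency. One decomposes the symbol in a way that commutes with translations, selects trees for each function separately, and estimates all the resulting \emph{vector-trees}, whose number is controlled by a product. The form $\Lambda_\mu$ has a single modulation parameter, so this may look wasteful. Its advantage is that the selection makes no reference to the relative scales of the functions, and so does not see the degeneration. It leads to a quantitative form of Theorem \ref{lm} (Proposition \ref{tree}), after which the operator can be summed at each point $x$ separately.

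We use other known ideas too. Sorting frequencies by the size of local Fourier coefficients and discarding exceptional sets goes back to \cite{Ca}. The counting estimates are of the type found in \cite{LT1,DO}. Phase space projections and summation by parts are the tools of \cite{Th,MTTp,MTTu}. Controlling many trees by high moments is in the spirit of \cite{GHS}, and operators of Li--Muscalu type appear as a component of the variational estimates in \cite{DMT}. The proof below assumes only classical Littlewood--Paley, maximal function and interpolation theory.

\section{Notation}

Implicit constants may depend on $n$, $\kappa$, the exponents and the constants in \eqref{mikh}. The number of derivatives required depends only on $n$ and the exponents. We write $e(y):=e^{2\pi iy}$. The coordinate vectors of $\R^n$ are $e_1,\dots,e_n$, the Hardy--Littlewood maximal operator is $M$, and $Q_\psi$ is the Fourier multiplier with symbol $\psi$.

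Fix a smooth even $\Phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $S_l:=Q_{\Phi(2^{-l}\cdot)}$ and $\Delta_l:=S_l-S_{l-1}$. For $a\ge1$ we use Peetre's maximal function
\[
[h]_{l,a}(x):=\sup_y|h(y)|(1+2^l|x-y|)^{-a}.
\]
It decreases in $l$ and $a$. It changes by a bounded factor if $x$ moves by $O(2^{-l})$ or $l$ by $O(1)$.

An integer $A\ge2$ is fixed in Section \ref{weak}. A \emph{bump of level $l$} is a function $\psi$ supported in $\{|\xi|\lesssim2^l\}$ with $|\psi^{(b)}|\lesssim2^{-lb}$ for $b\le A+4$. It is \emph{lacunary} if it is supported in $\{2^{l-c}\le|\xi|\le2^{l+c}\}$, with $c=O(1)$. The decay of the kernel gives
\begin{equation}\label{peetre}
[Q_\psi h]_{l,a}\lesssim\min\big([h]_{l,a},Mh\big)\qquad(1\le a\le A+2).
\end{equation}

For a countable family $(h_\alpha)$ we write $\|h_\alpha\|_{t,s}:=\|(\sum_\alpha|h_\alpha|^s)^{1/s}\|_{L^t}$. If $1<s,t<\infty$, then
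\begin{gather}
\Big\|Mh_\alpha+\Big(\sum_l(M\Delta_lh_\alpha)^2\Big)^{1/2}\Big\|_{t,s}\lesssim\|h_\alpha\|_{t,s},\label{LP1}\\
\Big\|\sup_b\Big|\sum_{l\le b}h_{\alpha,l}\Big|\Big\|_{t,s}\lesssim\Big\|\Big(\sum_l|h_{\alpha,l}|^2\Big)^{1/2}\Big\|_{t,s},\label{LP2}
\end{gather}
where in \eqref{LP2} the sums in $l$ are finite and $h_{\alpha,l}$ has spectrum in $\{2^{l-c}\le|\xi|\le2^{l+c}\}$. For a single function in $L^2(w)$ with $w\in A_2$, \eqref{LP1} follows from the weighted maximal and Littlewood--Paley inequalities \cite{Ku}. Inequality \eqref{LP2} follows from it by duality, after splitting $l$ into residue classes so that each partial sum is $S_{b+c}$ of the full sum. Extrapolation \cite{CMP} gives the stated versions.

\section{Extending and decomposing the symbol}

We first deduce the estimates of Theorem \ref{main} from Theorem \ref{op}(a). Let $\Gamma=\R\one$, which lies in $D_v^{-1}\HH$. Write $\eta=\eta'+\eta''$, where $\eta'$ is the orthogonal projection of $\eta$ onto that hyperplane, and set
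\[
m(\eta):=\mu(D_v\eta')\,\Phi\big(|\eta''|/\dist(\eta',\Gamma)\big).
\]
On the support of $m$ we have $\dist(\eta,\Gamma)\sim\dist(\eta',\Gamma)$. So \eqref{mikh} holds uniformly in $v$, and $m_{D_v}=\mu$ on $\HH$.

If $1<p_j<\infty$ and $\sum_j1/p_j=1$, at most one $p_j$ is smaller than $2$. As $n\ge3$, \eqref{range} holds with $r=1$. Thus $T_{m_{D_v}}(f_1,\dots,f_n)$ belongs to $L^1$, with a uniform bound. Its Fourier transform at $0$ equals $\Lambda_\mu(f_1,\dots,f_n)$, and \eqref{unif} follows.

We turn to Theorem \ref{op}. A diagonal matrix with entries of modulus between $1$ and $2$ can be absorbed into $m$ and $\Gamma$. We may therefore assume that $D=\diag(2^{L_1},\dots,2^{L_n})$ with $L_j\in\Z$. For a symbol $\sigma$ we abbreviate
\[
T[\sigma]:=T_{\sigma\circ D^{-1}}(f_1,\dots,f_n).
\]
Write $m=\sum_{k\in\Z}m_k$, where
\[
m_k(\eta):=m(\eta)\big(\Phi(2^{-k}\dist(\eta,\Gamma))-\Phi(2^{1-k}\dist(\eta,\Gamma))\big).
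\]
Then $m_k$ is supported where $2^{k-1}\le\dist(\eta,\Gamma)\le2^{k+1}$, and $|\partial^\alpha m_k|\lesssim2^{-k|\alpha|}$. In case (b), each $m_k$ is invariant under $\Gamma$. We call $N$ \emph{admissible} if $N=0$ in case (a), and if $N\in\R^n$ in case (b).

\section{Weak type estimates}\label{weak}

What we prove directly is the following statement.

\begin{theorem}\label{disc}
Assume \eqref{range}. Let $f_j$ be Schwartz functions with $\|f_j\|_{p_j}=1$, and let $k_*\in\mathbb N$. There is a set $\Omega$ with $|\Omega|\lesssim1$ such that
\[
\Big|\sum_{|k|\le k_*}T[m_k(\cdot-N)](x)\Big|\lesssim1
\]
for all $x\notin\Omega$ and all admissible $N$. The constants do not depend on $k_*$ or $D$.
\end{theorem}

Let $k_*\to\infty$ and use Fatou's lemma. A common dilation of the $f_j$ only multiplies $D$ by a scalar, so we obtain the bounds of Theorem \ref{op} with $L^{p,\infty}$ in place of $L^p$. The set of exponents satisfying \eqref{range} is open. After linearizing the supremum in $N$, the multilinear Marcinkiewicz theorem \cite[Section 7.2]{Gr} gives the strong bounds. It remains to prove Theorem \ref{disc}.

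By \eqref{range} we can fix exponents with
\[
\max(2,p_j')<\tilde q_j<q_j,\qquad\sum_j1/q_j>r.
\]
Put $\theta_j:=rq_j^{-1}/\sum_iq_i^{-1}$. Then $0\le\theta_j\le1$, $\sum_j\theta_j=r$ and $\theta_jq_j<1$. Fix $\varepsilon\in(0,1/2)$ and an integer $A\ge2$ such that, for all $j$,
\begin{equation}\label{par}
(1+\varepsilon)\theta_jq_j\le1-\varepsilon,\qquad(A-1)(\tilde q_j-2)>1.
\end{equation}
From now on $\lambda$ and $\lambda_j$ denote numbers in $\{1,\frac12,\frac14,\dots\}$.

\section{Tiles, sizes and energies}

For a function $f$ and $\eta\in\R$ put $f^\eta(y):=e(-\eta y)f(y)$.

\begin{definition}
Let $F(x,\eta,l):=[S_lf^\eta]_{l,A}(x)$. The \emph{size} of $f$ at $(x,\eta,l)$ is
\[
\rho(x,\eta,l):=\sup\{F(x,\eta',l'):l'\le l,\ |\eta'-\eta|\le2^l\}.
\]
A \emph{tile} $P$ consists of a dyadic interval $I_P$, of length $2^{-l_P}$ and center $c_P$, and a frequency $\eta_P\in2^{l_P}\Z$. We put $\omega_P:=\eta_P+[-2^{l_P+3},2^{l_P+3}]$ and $F(P):=F(c_P,\eta_P,l_P+2)$. Tiles are \emph{disjoint} if the rectangles $I_P\times\omega_P$ are.
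\end{definition}

The size increases with $l$. By \eqref{peetre} we have $\rho(x,\eta,l)\lesssim Mf(x)$, and
\begin{equation}\label{tile}
F(x,\eta,l_P)\lesssim F(P)\qquad\text{if }x\in I_P,\ |\eta-\eta_P|\le2^{l_P}.
\end{equation}
The next lemma serves as our energy estimate.

\begin{lemma}\label{energy}
Let $1<p<\infty$, $q>\max(2,p')$ and $(A-1)(q-2)>1$. For every family of pairwise disjoint tiles,
\[
\Big\|\Big(\sum_PF(P)^q1_{I_P}\Big)^{1/q}\Big\|_p\lesssim\|f\|_p.
\]
\end{lemma}

\begin{proof}
We may assume that the family is finite. Choosing a point where the supremum defining $F(P)$ is nearly attained, we get $F(P)\le2|\langle f,\phi_P\rangle|$. Here $\phi_P$ has spectrum in $\omega_P$ and
\[
|\phi_P(y)|\lesssim|I_P|^{-1}(1+|y-c_P|/|I_P|)^{-A}.
\]
We fix the $\phi_P$ and estimate the linear map $f\mapsto(\langle f,\phi_P\rangle1_{I_P})_P$.

Given $P$, consider the tiles $P'$ with $|I_{P'}|\le|I_P|$ and $\omega_{P'}\cap\omega_P\ne\emptyset$. Each $\omega_{P'}$ contains an endpoint of $\omega_P$, so the intervals $I_{P'}$ overlap at most twice. Hence, for any subfamily and any unimodular $\epsilon_P$,
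\[
\Big\|\sum_P\epsilon_P|I_P|\phi_P\Big\|_2^2\lesssim\sum_P\sum_{P'}\int_{I_{P'}}\Big(1+\frac{|y-c_P|}{|I_P|}\Big)^{-2}dy\lesssim\sum_P|I_P|.
\]
Pairing with $f$ shows that the tiles with $|\langle f,\phi_P\rangle|>\tau$ satisfy $\sum|I_P|\lesssim\tau^{-2}\|f\|_2^2$. Interpolation with the trivial $L^\infty$ bound gives
\begin{equation}\label{bessel}
\sum_P|I_P||\langle f,\phi_P\rangle|^{u}\lesssim\|f\|_u^u\qquad(2<u<\infty).
\end{equation}
This settles the case $p=q$.

If $p<q$, choose $\vartheta$ with $1/p-1/q<\vartheta<1-2/q$, which is possible since $q>p'$. By \eqref{bessel} our map takes $L^u$ into $L^u(\ell^u)$ for $u=(1-\vartheta)q$. By the maximal theorem it takes $L^w$ into $L^w(\ell^\infty)$ for $w=\vartheta/(1/p-1/q)>1$. Complex interpolation gives the claim.

Let $p>q$. Fix a dyadic $J$ and consider only the tiles with $I_P\subset J$. For functions supported in $2^{i+1}J\setminus2^iJ$, $i\ge1$, the $L^\infty$ bound improves by a factor $2^{-i(A-1)}$. The operator norm in \eqref{bessel}, with $u=q$, then improves by $2^{-i(A-1)(1-2/q)}$. Since $(A-1)(1-2/q)>1/q$, summation in $i$ gives
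\[
\sum_{I_P\subset J}|I_P||\langle f,\phi_P\rangle|^q\lesssim\int_JM(|f|^q).
\]
Given $g\ge0$, apply this to the maximal $I_P$ on which the average of $g$ exceeds $\tau$, and integrate in $\tau$. We obtain
\[
\sum_P|\langle f,\phi_P\rangle|^q\int_{I_P}g\lesssim\int M(|f|^q)\,Mg\lesssim\|f\|_p^q\|g\|_{(p/q)'}.
\]
Duality finishes the proof.
\end{proof}

\section{Trees and vector-trees}

We now select trees for each $f_j$ separately. Let $c_1>0$ be a small constant, and consider the tiles with $F(P)>c_1\lambda$, where $F$ is formed with $f_j$. Their lengths are bounded above, since $F(P)\lesssim|I_P|^{-1/p_j}$. Going from long intervals to short ones, choose a maximal family of pairwise disjoint such tiles. Each of the original tiles meets a chosen one whose interval is at least as long.

Let $\nu_{j,\lambda}$ be the sum of $1_{I_P}$ over the chosen tiles. Lemma \ref{energy} gives $\|\lambda\nu_{j,\lambda}^{1/\tilde q_j}\|_{p_j}\lesssim1$. Consequently
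\begin{equation}\label{count}
|\{\nu_{j,\lambda}\ge1\}|\lesssim\lambda^{-p_j},\qquad|\{\nu_{j,\lambda}>\lambda^{-q_j}\}|\lesssim\lambda^{p_j(q_j/\tilde q_j-1)}.
\end{equation}
With a small constant $c_2>0$, define
\[
\Omega_0:=\bigcup_j\{Mf_j>c_2\}\cup\bigcup_{j,\lambda}\{\nu_{j,\lambda}>\lambda^{-q_j}\}.
\]
Then $|\Omega_0|\lesssim1$.

Let $\T_{j,\lambda}$ be the set of chosen tiles for which $I_P\not\subset\{\nu_{j,\lambda}>\lambda^{-q_j}\}$. We call them \emph{tops}. Dyadic intervals with a common point are nested, so every point lies in at most $\lambda^{-q_j}$ of the intervals of these tops. Hence $\T_{j,\lambda}$ splits into at most $\lambda^{-q_j}$ \emph{layers}, each with pairwise disjoint intervals.

The \emph{tree} with top $P$ is the sequence of functions $S_lf_j^{\eta_P}$, $l\ge l_P$, on $I_P$. A \emph{vector-tree} is any choice of one top $P_j\in\T_{j,\lambda_j}$ for each $j$. No relation between the $P_j$ is imposed.

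When $x\notin\Omega_0$ is fixed, we write $\rho_j(\eta,k)$ for the size of $f_j$ at $(x,2^{L_j}\eta,k+L_j)$. Thus $\rho_j\le1$.

\begin{lemma}\label{top}
If $x\notin\Omega_0$ and $\rho_j(\eta,k)>\lambda/2$, then there is $P\in\T_{j,\lambda}$ with
\[
x\in I_P,\qquad l_P\le k+L_j,\qquad|2^{-L_j}\eta_P-\eta|\le2^{k+5}.
\]
\end{lemma}

\begin{proof}
Put $l=k+L_j$. There are $l'\le l$ and $\eta'$ with $|\eta'-2^{L_j}\eta|\le2^l$ and $F(x,\eta',l')>\lambda/2$. By \eqref{tile}, if $c_1$ is small, some tile $P'$ with $x\in I_{P'}$, $l_{P'}=l'$ and $|\eta_{P'}-\eta'|\le2^{l'}$ has $F(P')>c_1\lambda$. It meets a chosen tile $P$ with $I_P\supset I_{P'}$, so $|\eta_P-\eta_{P'}|\le2^{l'+4}$. Since $x\notin\Omega_0$, the tile $P$ is a top.
\end{proof}

Next let $\sigma$ be supported in the cube $\zeta+[-2^{k+b},2^{k+b}]^n$, where $b=O(1)$ is a nonnegative integer, and let $|\partial^\alpha\sigma|\lesssim2^{-k|\alpha|}$. Put $\xi_j=2^{L_j}\zeta_j$. Then
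\begin{equation}\label{kernel}
T[\sigma](x)=e\Big(x\sum_j\xi_j\Big)\int_{\R^n}K(y)\prod_j\big(S_{k+b+L_j}f_j^{\xi_j}\big)(x-2^{-k-L_j}y_j)\,dy,
\end{equation}
where $\widehat K(\eta)=\sigma(\zeta+2^k\eta)$. With enough derivatives in \eqref{mikh}, we have $|K(y)|\lesssim(1+|y|)^{-n(A+5)}$. In particular
\begin{equation}\label{box}
|T[\sigma](x)|\lesssim\prod_j\rho_j(\zeta_j,k+b).
\end{equation}

Fix $C_0:=32\kappa$, $R:=8C_0+4$, and an integer $B$ with $2^B\ge4R$. Let $\varphi$ be a smooth function on $\R^n$, equal to $1$ on $\{|\eta|\le R\}$ and supported in $\{|\eta|<2R\}$. For $\zeta\in\Gamma+N$ put
\[
\sigma_k^\zeta(\eta):=m_k(\eta-N)\,\varphi(2^{-k}(\eta-\zeta)).
\]
The central estimate says that these pieces can be summed over all scales at almost no cost compared with \eqref{box}.

\begin{proposition}\label{tree}
There is a set $\Omega\supset\Omega_0$ with $|\Omega|\lesssim1$ such that, for all $x\notin\Omega$, all admissible $N$, all $\zeta\in\Gamma+N$ and all $k'\le k_*$,
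\[
\Big|\sum_{-k_*\le k\le k'}T[\sigma_k^\zeta](x)\Big|\lesssim\prod_{j=1}^n\rho_j(\zeta_j,k'+B)^{1-\varepsilon}.
\]
\end{proposition}

We prove this in Section \ref{pfprop}. First we show how it is used.

\section{Proof of Theorem \ref{disc}}

Fix $x\notin\Omega$ and an admissible $N$. Put
\[
\Xi_{j,\lambda}:=\{2^{-L_j}\eta_P:P\in\T_{j,\lambda},\ x\in I_P\},
\]
so that $\#\Xi_{j,\lambda}\le\lambda^{-q_j}$. For an integer $\nu\ge0$, let $Z_\nu$ be the set of $z\in\Gamma+N$ with the following property: for some $J$ with $|J|=r$ and some $(\lambda_j)_{j\in J}$,
\[
\prod_{j\in J}\lambda_j^{-q_j}\le2^\nu\qquad\text{and}\qquad z_j\in\Xi_{j,\lambda_j}\quad(j\in J).
\]
Put $Z_{-1}:=\emptyset$. The sets $Z_\nu$ increase. Any $r$ coordinates determine a point of $\Gamma+N$, so
\begin{equation}\label{Z}
\#Z_\nu\lesssim(\nu+1)^r2^\nu.
\end{equation}

\begin{lemma}\label{small}
If $\nu\ge0$, $\zeta\in\Gamma+N$ and $\dist(\zeta,Z_{\nu-1})>C_02^k$, then
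\[
\prod_j\rho_j(\zeta_j,k)^{1-\varepsilon}\lesssim2^{-(1+\varepsilon)\nu}.
\]
\end{lemma}

\begin{proof}
We may assume that $\nu\ge1$ and that no size vanishes. Choose $\lambda_j$ with $\lambda_j/2<\rho_j(\zeta_j,k)\le\lambda_j$. Let $|J|=r$. By Lemma \ref{top} and \eqref{nondeg}, there is $z\in\Gamma+N$ with $z_j\in\Xi_{j,\lambda_j}$ for $j\in J$ and $|z-\zeta|\le C_02^k$. Then $z\notin Z_{\nu-1}$, and so $\prod_{j\in J}\lambda_j^{q_j}<2^{1-\nu}$.

The vector $(\theta_j)$ is a convex combination of the indicator vectors of these sets $J$. Therefore $\prod_j\lambda_j^{\theta_jq_j}\le2^{1-\nu}$. Now use \eqref{par}.
\end{proof}

Enumerate $\bigcup_\nu Z_\nu$ by listing $Z_0$, then $Z_1\setminus Z_0$, and so on. Put $C_1:=2^BC_0$. Call a point \emph{active at scale $k$} if every earlier point is at distance more than $C_12^k$ from it. A point active at one scale is active at all smaller scales. Since $C_1\ge4R$, the bumps $\varphi(2^{-k}(\cdot-z))$ belonging to the points active at scale $k$ have disjoint supports. Write
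\[
m_k(\cdot-N)=\sum_{z\text{ active at scale }k}\sigma_k^z+\tau_k.
\]
Then $|\partial^\alpha\tau_k|\lesssim2^{-k|\alpha|}$. We estimate the two parts separately.

\smallskip
\emph{The active points.} Let $z\in Z_\nu\setminus Z_{\nu-1}$, and let $k'\le k_*$ be the largest scale at which it is active. Then $\dist(z,Z_{\nu-1})>C_02^{k'+B}$. By Proposition \ref{tree} and Lemma \ref{small}, the point $z$ contributes $O(2^{-(1+\varepsilon)\nu})$. By \eqref{Z}, the sum over all $z$ is $O(1)$.

\smallskip
\emph{The remainder.} Let $\mathcal N_k$ be a maximal $2^k$-separated subset of $\Gamma+N$. A smooth partition of unity splits $\tau_k$ into pieces $\tau_{k,\zeta}$, $\zeta\in\mathcal N_k$, supported in $\{|\eta-\zeta|\le2^{k+2}\}$. Let $\nu(k,\zeta)$ be the least $\nu$ with $\dist(\zeta,Z_\nu)\le4C_02^k$. By \eqref{box} and Lemma \ref{small},
\[
|T[\tau_{k,\zeta}](x)|\lesssim2^{-(1+\varepsilon)\nu(k,\zeta)},
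\]
and the left side vanishes if there is no such $\nu$. In view of \eqref{Z}, it suffices to show that
\begin{equation}\label{few}
\#\{(k,\zeta):\tau_{k,\zeta}\not\equiv0,\ \nu(k,\zeta)=\nu\}\lesssim\#Z_\nu.
\end{equation}

Take such a pair, and a point $z\in Z_\nu$ with $|z-\zeta|\le4C_02^k$. Let $z'$ be the first point of the enumeration within $8C_02^k$ of $\zeta$. If $z'$ were active at scale $k$, its bump would equal $1$ on $\{|\eta-\zeta|\le2^{k+2}\}$, and $\tau_{k,\zeta}$ would vanish. So some earlier point $z''\in Z_\nu$ satisfies $|z''-z'|\le C_12^k$. By the choice of $z'$ we have $|z''-\zeta|>8C_02^k$. Thus $z$ and $z''$ are points of $Z_\nu$, within $O(2^k)$ of $\zeta$, with $|z-z''|>4C_02^k$.

Reorder $Z_\nu$ as $w_1,w_2,\dots$, so that each $w_i$ is as far as possible from its predecessors. Let $d_i$ be this distance, with $d_1=\infty$. The $d_i$ are nonincreasing, and every point of $Z_\nu$ lies within $C_02^k$ of some $w_i$ with $d_i>C_02^k$. The points so attached to $z$ and $z''$ are distinct, and their distance is $O(2^k)$. The later of the two therefore has $d_i\sim2^k$ and $|w_i-\zeta|\lesssim2^k$. For each $i$, only $O(1)$ pairs $(k,\zeta)$ have these two properties. This proves \eqref{few}, and Theorem \ref{disc} follows.

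\section{Phase space projections}

To prove Proposition \ref{tree}, we replace the part of a tree where the size is at most $\lambda$ by a single function of magnitude about $\lambda$.

Fix $P\in\T_{j,\lambda}$, and put $l_*:=k_*+B+L_j$. For $l_P\le l\le l_*$, call a dyadic interval $J\subset I_P$ of length $2^{-l}$ \emph{good} if it contains a point $x$ with
\[
F(x,\eta_P,l')\le\lambda\qquad\text{for all }l'\le l.
\]
Let $E_l$ be the union of these intervals, and let $E_l:=\emptyset$ for $l>l_*$. The sets $E_l$ decrease. Let $\J_l$ consist of the good intervals of length $2^{-l}$ with $3J\not\subset E_{l+1}$. Put
\[
\J_P:=\bigcup_l\J_l,\qquad\Theta_P:=\sum_{J\in\J_P}(M1_J)^2.
\]

\begin{lemma}\label{pack}
If $1<s\le t<\infty$, then $\|\Theta_P\|_{t,s}\lesssim\lambda^{-(p_j+q_j)/s}$, where $P$ ranges over $\T_{j,\lambda}$.
\end{lemma}

\begin{proof}
The maximal dyadic intervals $W\subset I_P$ that are not good are disjoint. If $J\in\J_P$, then the closure of $3J$ contains an endpoint of $I_P$, or an endpoint of some $W$ with |$W|\ge|J|/2$. A given endpoint accounts for $O(1)$ intervals $J$ of each length.

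Fix a dyadic $J_0$ and consider only $J\subset J_0$. An interval $W\subset3J_0$ accounts for total length $O(|W|)$. The endpoints of $I_P$, and the $O(1)$ other intervals $W$ with an endpoint in the closure of $3J_0$, account for total length $O(|J_0|)$. So $\sum_{J\in\J_P,\,J\subset J_0}|J|\lesssim|J_0|$. The John--Nirenberg inequality gives $\|\sum_{J\in\J_P}1_J\|_t^t\lesssim|I_P|$.

For a layer $\mathcal L$, the Fefferman--Stein inequality and \eqref{count} now yield
\[
\Big\|\sum_{P\in\mathcal L}\Theta_P\Big\|_t\lesssim\Big\|\sum_{P\in\mathcal L}\sum_{J\in\J_P}1_J\Big\|_t\lesssim\Big(\sum_{P\in\mathcal L}|I_P|\Big)^{1/t}\lesssim\lambda^{-p_j/t}.
\]
There are at most $\lambda^{-q_j}$ layers. Minkowski's inequality in $L^{t/s}$ completes the proof.
\end{proof}

\begin{lemma}\label{proj}
There is a Schwartz function $G_P$ with the following properties.
\begin{itemize}
\item[(i)] $|G_P|\lesssim\lambda\Theta_P$ everywhere.
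\item[(ii)] Let $x\in E_{l_1}$, and let $\psi_l$ be lacunary bumps of level $l$, with constant $c$. Then
\[
\sum_{l_P+c+2<l\le l_1-c-2}\big[Q_{\psi_l}(f_j^{\eta_P}-G_P)\big]_{l,A+2}(x)\lesssim\lambda\Theta_P(x).
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $I_P$ is not good, take $G_P=0$. Otherwise write $u_l:=S_lf_j^{\eta_P}$ and $v_l:=u_l-u_{l-1}$. Fix a Schwartz function $K_0$ with integral $1$ and spectrum in $[-\frac14,\frac14]$. Put
\[
\chi_l:=1_{E_l}*2^lK_0(2^l\cdot),\qquad G_P:=\sum_{l>l_P}v_l\chi_l.
\]
This is a finite sum. For $E_l\neq\emptyset$, let $d_l(y):=1+2^l\dist(y,\bigcup\J_l)$. Then $\sum_ld_l^{-2}\lesssim\Theta_P$.

The sets $E_l\setminus E_{l+1}$, $\partial E_l$ and $\partial E_{l+1}$ lie in the closure of $\bigcup\J_l$. The rapid decay of $K_0$ therefore gives $|\chi_l-\chi_{l+1}|\lesssim d_l^{-A-2}$. The intervals of $\J_l$ are good, so $|u_l|\lesssim\lambda d_l^A$. Since $\J_{l_P}=\{I_P\}$, we also have $|\chi_{l_P}|\lesssim d_{l_P}^{-A-2}$. Now (i) follows from
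\[
G_P=\sum_{l\ge l_P}u_l(\chi_l-\chi_{l+1})-u_{l_P}\chi_{l_P}.
\]

Let $x\in E_l$ with $l>l_P$. Then $|v_l(y)|\lesssim\lambda(1+2^l|x-y|)^A$ for all $y$. If $|x-y|\le\frac12\dist(x,\partial E_l)$, then $|1-\chi_l(y)|\lesssim d_l(x)^{-2}$. Otherwise $d_l(x)\lesssim1+2^l|x-y|$. In both cases we get the bound needed for
\begin{equation}\label{err}
[v_l(1-\chi_l)]_{l,A+2}(x)\lesssim\lambda d_l(x)^{-2}.
\end{equation}
Finally, $f_j^{\eta_P}-G_P=u_{l_P}+\sum_{l'>l_P}v_{l'}(1-\chi_{l'})$, and the term with index $l'$ has spectrum in $\{2^{l'-2}\le|\xi|\le2^{l'+2}\}$. For $l$ in the range of (ii), the operator $Q_{\psi_l}$ annihilates $u_{l_P}$ and all terms with $|l'-l|>c+2$. So (ii) follows from \eqref{peetre} and \eqref{err}.
\end{proof}

We also need a maximal, vector-valued form of the uniform paraproduct estimate of \cite{MTTp}. Its proof is given in Section \ref{pflem}.

\begin{lemma}\label{para}
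Let $s\ge2$ and $t=ns$. Fix $i$ and $S\subset\{1,\dots,n\}\setminus\{i\}$, and put $S':=S\cup\{i\}$. For each $j\in S'$ let $(G_{j,\alpha_j})_{\alpha_j}$ be a countable family of Schwartz functions. Let $\psi_{\alpha_i,k}$ be lacunary bumps of level $k+B+L_i$, with uniform constants. For $\vec\alpha=(\alpha_j)_{j\in S'}$ define
\[
\Pi_{\vec\alpha}:=\sup_{-k_*\le k_1\le k_2\le k_*}\Big|\sum_{k=k_1}^{k_2}Q_{\psi_{\alpha_i,k}}G_{i,\alpha_i}\prod_{j\in S}S_{k+B+L_j}G_{j,\alpha_j}\Big|.
\]
Then, uniformly in $k_*$ and the $L_j$,
\[
\|\Pi_{\vec\alpha}\|_{t/|S'|,\,s}\lesssim\prod_{j\in S'}\|G_{j,\alpha_j}\|_{t,s}.
\]
\end{lemma}

\section{Proof of Proposition \ref{tree}}\label{pfprop}

\emph{The exceptional set.} For $P\in\T_{i,\lambda}$ we define a point $\gamma_P\in\Gamma$. In case (a) it is the point whose $i$-th coordinate is $2^{-L_i}\eta_P$. In case (b) it is $0$. Put
\[
\psi_{P,k}(\xi):=m_k(\gamma_P+2^{-L_i}\xi e_i)\,\varphi(2^{-k-L_i}\xi e_i).
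\]
This vanishes unless $2^{k+L_i-1}\le|\xi|\le2^{k+L_i+B}$, so it is a lacunary bump of level $k+B+L_i$. It depends on no top other than $P$. This is where the hypotheses of (a) and (b) enter.

Choose $s\ge2$ with $(p_j+q_j)/s\le\varepsilon/2$ for all $j$, and let $t=ns$. For $P\in\T_{j,\lambda}$ put
\[
V_P:=\lambda\Theta_P+MG_P+\Big(\sum_l(M\Delta_lG_P)^2\Big)^{1/2}.
\]
Lemmas \ref{pack} and \ref{proj}(i), together with \eqref{LP1}, give
\[
\|G_P\|_{t,s}+\|V_P\|_{t,s}\lesssim\lambda^{1-\varepsilon/2}.
\]
Given $i$, $S$ and $(\lambda_j)_{j\in S'}$, apply Lemma \ref{para} to the families $(G_P)_{P\in\T_{j,\lambda_j}}$ and the bumps $\psi_{P,k}$. Call the resulting maximal functions $\Pi^{i,S}_{\vec P}$. By Chebyshev's inequality,
\begin{gather*}
\big|\{\sup_PV_P>\lambda^{1-\varepsilon}\}\big|\lesssim\lambda^{\varepsilon s/2},\\
\Big|\Big\{\sup_{\vec P}\Pi^{i,S}_{\vec P}>\prod_{j\in S'}\lambda_j^{1-\varepsilon}\Big\}\Big|\lesssim\prod_{j\in S'}\lambda_j^{\varepsilon s/2}.
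\end{gather*}
Let $\Omega$ be the union of $\Omega_0$ and all these sets. The bounds are summable in $\lambda$ and $\lambda_j$, so $|\Omega|\lesssim1$.

\smallskip
\emph{Choosing a vector-tree.} Fix $x\notin\Omega$, $N$, $\zeta$ and $k'$. By \eqref{box}, a scale $k$ at which some $\rho_j(\zeta_j,k+B)$ vanishes contributes nothing. Group the other scales according to the numbers $\lambda_j$ for which
\[
\lambda_j/2<\rho_j(\zeta_j,k+B)\le\lambda_j\qquad(1\le j\le n).
\]
The sizes are monotone in $k$, so each group is an interval $[k_1,k_2]$. Only values $\lambda_j\le2\rho_j(\zeta_j,k'+B)$ occur. Summing geometric series, we see that it suffices to prove
\begin{equation}\label{goal}
\Big|\sum_{k=k_1}^{k_2}T[\sigma_k^\zeta](x)\Big|\lesssim\prod_j\lambda_j^{1-\varepsilon}.
\end{equation}
By \eqref{box}, each term is $O(\prod_j\lambda_j)$. We may therefore restrict the sum to $k_1+c_0\le k\le k_2-c_0$, where $c_0$ is a large constant, and assume that this range is not empty. All sums in $k$ below are over this range.

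Lemma \ref{top}, applied at scale $k_1+B$, gives tops $P_j\in\T_{j,\lambda_j}$ with $x\in I_{P_j}$ and $l_{P_j}\le k_1+B+L_j$. The point $\zeta':=(2^{-L_j}\eta_{P_j})_j$ satisfies $|\zeta'_j-\zeta_j|\le2^{k_1+B+5}\le2^{k_2+B}$. Write $g_j:=f_j^{\eta_{P_j}}$. The bound $\rho_j(\zeta_j,k_2+B)\le\lambda_j$ implies
\begin{equation}\label{good}
[S_lg_j]_{l,A}(x)\le\lambda_j\qquad\text{for all }l\le k_2+B+L_j.
\end{equation}
So $x$ belongs to the set $E_{k_2+B+L_j}$ of the top $P_j$. If $c_0$ is large, Lemma \ref{proj}(ii) covers all the levels $k+B+L_j$ in our range.

\smallskip
\emph{Expanding the product.} Put $U_{j,k}:=S_{k+B+L_j}g_j$. For large $c_0$, the symbol $\sigma_k^\zeta$ is supported in $\zeta'+[-2^{k+B},2^{k+B}]^n$ and vanishes at $\zeta'$. Apply \eqref{kernel} with center $\zeta'$ and $b=B$. The kernel has integral zero, and the unimodular factor in front does not depend on $k$. Write
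\[
U_{j,k}(x-2^{-k-L_j}y_j)=U_{j,k}(x)+\delta_{j,k}(y_j).
\]
With $l=k+B+L_j$ and $w_{j,k}:=[2^{-l}U_{j,k}']_{l,A+2}(x)$, we have
\[
|\delta_{j,k}(y_j)|\lesssim(1+|y_j|)^{A+3}w_{j,k},\qquad w_{j,k}\lesssim\lambda_j.
\]
Now expand the product over $j$. The term containing no $\delta$ integrates to zero.

Consider the terms containing at least two $\delta$'s. Let $l^-$ be the first level $l$ in our range. Writing $S_l=S_{l^-}+\sum_{l^-<l'\le l}\Delta_{l'}$, we get
\[
w_{j,k}\lesssim2^{l^--l}\lambda_j+\sum_{l^-<l'\le l}2^{l'-l}[\Delta_{l'}g_j]_{l',A+2}(x).
\]
Split $g_j=G_{P_j}+(g_j-G_{P_j})$, and use \eqref{peetre} and Lemma \ref{proj}(ii). This gives
\[
\Big(\sum_kw_{j,k}^2\Big)^{1/2}\lesssim\lambda_j+V_{P_j}(x)\lesssim\lambda_j^{1-\varepsilon}.
\]
By the Cauchy--Schwarz inequality, these terms obey \eqref{goal}.

The term containing only $\delta_{i,k}$ equals
\[
Q_{\tilde\psi_k}g_i(x)\prod_{j\ne i}U_{j,k}(x),\qquad\tilde\psi_k(\xi):=\sigma_k^\zeta(\zeta'+2^{-L_i}\xi e_i).
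\]
We compare $\tilde\psi_k$ with $\psi_{P_i,k}$. In case (a) we have $N=0$ and $\zeta\in\Gamma$, and \eqref{nondeg} gives $|\gamma_{P_i}-\zeta'|\lesssim2^{k_1}$. In case (b), invariance gives $m_k(\zeta'-N+\cdot)=m_k(\zeta'-\zeta+\cdot)$, and $|\zeta'-\zeta|\lesssim2^{k_1}$. In both cases $\tilde\psi_k-\psi_{P_i,k}$ is $2^{k_1-k}$ times a bump of level $k+B+L_i$, supported where $|\xi|\le2^{k+B+L_i}$.

By \eqref{good}, replacing $\tilde\psi_k$ with $\psi_{P_i,k}$ costs $O(\prod_j\lambda_j)$ in total. By Lemma \ref{proj}(ii), replacing $g_i$ with $G_{P_i}$ then costs $O(\lambda_i^{1-\varepsilon}\prod_{j\ne i}\lambda_j)$. We are left with
\begin{equation}\label{left}
\sum_kQ_{\psi_{P_i,k}}G_{P_i}(x)\prod_{j\ne i}U_{j,k}(x).
\end{equation}

\smallskip
\emph{Passing to the projections.} Write
\[
U_{j,k}(x)=S_{k+B+L_j}G_{P_j}(x)+b_{j,k}.
\]
Then $|b_{j,k}|\lesssim\lambda_j+MG_{P_j}(x)$, and $b_{j,k}-b_{j,k-1}=\Delta_{k+B+L_j}(g_j-G_{P_j})(x)$. By Lemma \ref{proj}(ii), the supremum and the total variation of $k\mapsto b_{j,k}$ are both $O(\lambda_j^{1-\varepsilon})$.

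Expand the product in \eqref{left}, and let $S$ be the set of indices for which the $G_{P_j}$ term is taken. The remaining factor $\prod_{j\notin S'}b_{j,k}$ has supremum and total variation $O(\prod_{j\notin S'}\lambda_j^{1-\varepsilon})$. Summation by parts bounds the corresponding sum by a constant times
\[
\Pi^{i,S}_{\vec P}(x)\prod_{j\notin S'}\lambda_j^{1-\varepsilon}\le\prod_j\lambda_j^{1-\varepsilon},
\]
since $x\notin\Omega$. This proves \eqref{goal} and the proposition.

\section{Proof of Lemma \ref{para}}\label{pflem}

We suppress the indices $\alpha_j$. Whenever we multiply two families, their index sets are independent, so the $\ell^s$ norm of the product factors at each point. For a family of sequences $W=(W_k)_{k\le k_*}$ put
\[
\tn W_u:=\Big\|\sup_k|W_k|+\Big(\sum_k|W_k-W_{k-1}|^2\Big)^{1/2}\Big\|_{u,s}.
\]
We say that $W$ has \emph{speed $L$} if $W_k$ has spectrum in $\{|\xi|\lesssim2^{k+L}\}$. Let $1/u=1/u_1+1/u_2<1$. H\"older's inequality gives
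\begin{equation}\label{prod}
\tn{WW'}_u\lesssim\tn W_{u_1}\tn{W'}_{u_2}.
\end{equation}

Suppose that $W$ has speed $L$, that $L\le L'$, and that $h_k$ has spectrum in $\{|\xi|\sim2^{k+L'}\}$. Then $X_k:=\sum_{-k_*\le k'\le k}W_{k'}h_{k'}$ has speed $L'$, and
\begin{equation}\label{int}
\tn X_u\lesssim\tn W_{u_1}\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_{u_2,s}.
\end{equation}
The square function part of \eqref{int} is immediate. For the supremum, choose a constant $c$ so large that $W_{k-c}h_k$ has spectrum in $\{|\xi|\sim2^{k+L'}\}$, and apply \eqref{LP2} to these functions. The remaining terms $(W_k-W_{k-c})h_k$ are summed absolutely by the Cauchy--Schwarz inequality.

Put $Y^j_k:=S_{k+B+L_j}G_j$ and $h_k:=Q_{\psi_k}G_i$. By \eqref{peetre} and \eqref{LP1},
\[
\tn{Y^j}_t\lesssim\|G_j\|_{t,s},\qquad\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_{t,s}\lesssim\|G_i\|_{t,s}.
\]
Let $W$ be the product of the $Y^j$ with $j\in S$ and $L_j\le L_i$. By \eqref{prod} and \eqref{int}, the sequence $X_k=\sum_{-k_*\le k'\le k}W_{k'}h_{k'}$ has speed $L_i$, and its norm is controlled by the product of the norms of the functions used so far. If $W$ is an empty product, use \eqref{LP2} directly.

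Now insert the remaining factors $Y^j$ one at a time, in increasing order of $L_j$. Each step replaces $X_k$ by
\[
\sum_{k'\le k}(X_{k'}-X_{k'-1})Y^j_{k'}=X_kY^j_k-\sum_{k'\le k}X_{k'-1}(Y^j_{k'}-Y^j_{k'-1}),
\]
where $X_k=0$ for $k<-k_*$. The sequence $X$ has speed at most $L_j$, and $Y^j_k-Y^j_{k-1}$ has spectrum in $\{|\xi|\sim2^{k+L_j}\}$. So \eqref{prod} applies to the first term and \eqref{int} to the second. The new sequence has speed $L_j$.

All the exponents that occur are at least $t/n=s>1$. After the last step we have $\Pi_{\vec\alpha}\le2\sup_k|X_k|$, and the lemma follows.

\section{Sharpness}\label{sharp}

\emph{Necessity in Theorem \ref{main}.} Take $v=(\tau,1,\dots,1,2-n-\tau)$ and
\[
m(\eta)=\frac{\eta_1-\eta_2}{\dist(\eta,\R\one)}.
\]
A fixed multiple of $m_{D_v}|_{\HH}$ is adapted to $v$. As $\tau\to0^+$, this symbol tends almost everywhere to a nonzero multiple of $\operatorname{sgn}\xi_1$. So \eqref{unif} implies
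\[
\Big|\int(Hf_1)f_2\cdots f_n\Big|\lesssim\prod_j\|f_j\|_{p_j},
\]
where $H$ is the Hilbert transform. This fails for $p_1=1$ and for $p_1=\infty$, since $H$ is unbounded on $L^1$ and on $L^\infty$. By symmetry, no $p_j$ can equal $1$ or $\infty$.

\smallskip
In the next two examples $\beta$ is a smooth function on $\R^n$, equal to $1$ near $0$ and supported in a small ball. The function $g\neq0$ is Schwartz, with spectrum in a much smaller interval around $0$.

\smallskip
\emph{The range in Theorem \ref{op}(a).} Let $\Gamma=\R\one$ and $D=D_v$, where $v\in\HH$ has nonzero integer entries. For $1\le a\le K$, let $\epsilon_{j,a}=1$ if $p_j\le2$, and let $\epsilon_{j,a}$ be the Rudin--Shapiro signs if $p_j>2$. Put
\begin{gather*}
m(\eta)=\sum_a\Big(\prod_j\epsilon_{j,a}\Big)\beta(\eta-a\one-e_1),\\
f_j(x)=g(x)\sum_a\epsilon_{j,a}\,e\big(v_j(a\one+e_1)_j\,x\big).
\end{gather*}
Then \eqref{mikh} holds uniformly in $K$, and $\|f_j\|_{p_j}\lesssim K^{\min(1/2,1/p_j')}$. On the other hand, $|T_{m_D}(f_1,\dots,f_n)|=K|g|^n$. Hence (a) fails if the sum in \eqref{range} is less than $1$.

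\smallskip
\emph{The invariance in Theorem \ref{op}(b).} We adapt the example of \cite{CGHS}. Let $1\le r<n$, so that $e_1\notin\Gamma$. Choose widely separated points $\gamma_\epsilon\in\Gamma$, indexed by $\epsilon\in\{\pm1\}^K$, and put
\[
m(\eta)=\sum_\epsilon\sum_{k=1}^K\epsilon_k\,\beta\big(2^{-k}(\eta-\gamma_\epsilon)-e_1\big).
\]
Again \eqref{mikh} holds uniformly in $K$. Let $f_1(x)=g(x)\sum_{k=1}^Ke(2^kx)$, and let $f_j=g$ for $j\ge2$. Then $\|f_1\|_{p_1}\lesssim\sqrt K$. Taking $N=-\gamma_\epsilon$ gives
\[
C_m(f_1,\dots,f_n)(x)\ge|g(x)|^n\max_\epsilon\Big|\sum_k\epsilon_ke(2^kx)\Big|\ge\frac K2|g(x)|^n.
\]
So \eqref{mikh} alone does not imply any of the bounds in (b) when $r\ge1$.

\begin{thebibliography}{99}

\bibitem{Ca} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966).

\bibitem{CHL} J. Chen, M. Hsu and F. Y.-H. Lin, \emph{A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities}, arXiv:2403.04721.

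\bibitem{CGHS} M. Christ, L. Grafakos, P. Honz\'ik and A. Seeger, \emph{Maximal functions associated with Fourier multipliers of Mikhlin--H\"ormander type}, Math. Z. 249 (2005).

\bibitem{CMP} D. Cruz-Uribe, J. M. Martell and C. P\'erez, \emph{Weights, Extrapolation and the Theory of Rubio de Francia}, Birkh\"auser, 2011.

\bibitem{DO} F. Di Plinio and Y. Ou, \emph{A modulation invariant Carleson embedding theorem outside local $L^2$}, J. Anal. Math. 135 (2018).

\bibitem{DMT} Y. Do, C. Muscalu and C. Thiele, \emph{Variational estimates for the bilinear iterated Fourier integral}, J. Funct. Anal. 272 (2017).

\bibitem{Gr} L. Grafakos, \emph{Modern Fourier Analysis}, 3rd ed., Springer, 2014.

\bibitem{GHS} L. Grafakos, P. Honz\'ik and A. Seeger, \emph{On maximal functions for Mikhlin--H\"ormander multipliers}, Adv. Math. 204 (2006).

\bibitem{GL} L. Grafakos and X. Li, \emph{Uniform bounds for the bilinear Hilbert transforms, I}, Ann. of Math. 159 (2004).

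\bibitem{Hu} R. Hunt, \emph{On the convergence of Fourier series}, in Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968.

\bibitem{Ku} D. Kurtz, \emph{Littlewood--Paley and multiplier theorems on weighted $L^p$ spaces}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997).

\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999).

\bibitem{Li} X. Li, \emph{Uniform bounds for the bilinear Hilbert transforms, II}, Rev. Mat. Iberoam. 22 (2006).

\bibitem{LM} X. Li and C. Muscalu, \emph{Generalizations of the Carleson--Hunt theorem I. The classical singularity case}, Amer. J. Math. 129 (2007).

\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. 15 (2002).

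\bibitem{MTTp} C. Muscalu, T. Tao and C. Thiele, \emph{Uniform estimates on paraproducts}, J. Anal. Math. 87 (2002).

\bibitem{MTTu} C. Muscalu, T. Tao and C. Thiele, \emph{Uniform estimates on multi-linear operators with modulation symmetry}, J. Anal. Math. 88 (2002).

\bibitem{OT} R. Oberlin and C. Thiele, \emph{New uniform bounds for a Walsh model of the bilinear Hilbert transform}, Indiana Univ. Math. J. 60 (2011).

\bibitem{Th} C. Thiele, \emph{A uniform estimate}, Ann. of Math. 156 (2002).

\bibitem{UW} G. Uraltsev and M. Warchalski, \emph{The full range of uniform bounds for the bilinear Hilbert transform}, arXiv:2205.09851.

\bibitem{Va} H. Vandanjon, \emph{Multilinear Mikhlin multipliers with degenerate singularities}, arXiv:2609.18818.

\end{thebibliography}

\end{document}
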